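\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}

\begin{document}
\title[A dimension-free Shnirelman inequality]{On incompressible flows in convex bodies and a dimension-free Shnirelman inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

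\begin{abstract}
Let $f$ and $g$ be volume-preserving diffeomorphisms of the cube $[0,1]^\nu$, $\nu\ge 3$, isotopic to the identity. We prove that their geodesic distance is at most $C_0\|f-g\|_{L^2}$, where $C_0$ is an absolute constant. Schiffer and Zizza had obtained such a bound with a constant depending on $\nu$. We deduce it from an inequality for Brenier's generalised flows which holds, with the same constant, in every convex body of every dimension, and even for every log-concave measure. The proof applies stochastic localisation to both endpoints at once. This splits the displacement into blocks of scales, which are then moved simultaneously.
\end{abstract}
\maketitle

\section{Introduction}

Consider an ideal incompressible fluid filling the cube $M=[0,1]^\nu$. Its configurations form the group $\Dcal(M)$ of volume-preserving diffeomorphisms of $M$ that are smoothly isotopic to the identity through such maps. The kinetic energy equips this group with the distance
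\[
 \dist_{\Dcal(M)}(f,g)=\inf\Big\{\int_0^1\|\dot\varphi_t\|_{L^2(M)}\dd t\ :\ \varphi_t\in\Dcal(M),\ \varphi_0=f,\ \varphi_1=g\Big\},
\]
see \cite[Chapter IV]{AK}. A path is never shorter than its chord, so $\dist_{\Dcal(M)}(f,g)\ge\|f-g\|_{L^2}$. For $\nu\ge3$, Shnirelman \cite{Sh1,Sh2} proved a reverse bound $\dist_{\Dcal(M)}(f,g)\le C\|f-g\|_{L^2}^\alpha$, with $\alpha=\frac{2}{\nu+4}$ in \cite{Sh2}. The optimal exponent was conjectured in \cite{Z} and then established in \cite{SZ1}.

\begin{thm}[Schiffer and Zizza \cite{SZ1}]\label{thm:SZ}
For every $\nu\ge3$ there is $C(\nu)$ such that $\dist_{\Dcal(M)}(f,g)\le C(\nu)\|f-g\|_{L^2(M)}$ for all $f,g\in\Dcal(M)$.
\end{thm}

For $\nu=2$ this fails for smooth paths, but it holds for suitable paths of measure-preserving maps \cite{SZ2}. Both proofs rest on the grid structure of the cube, and the constant they give depends on the dimension. In this paper we show that neither the dimension nor the shape of the vessel matters, as long as the vessel is convex.

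\medskip

We work with the generalised flows of Brenier \cite{B}. Let $\mu$ be a probability measure on $\R^\nu$. A \emph{coupling} of $\mu$ is a probability measure $\eta$ on $\R^\nu\times\R^\nu$ both of whose marginals are $\mu$. A \emph{generalised incompressible flow} for $\eta$ is a probability measure $q$ on paths $\gamma\in C([0,1];\R^\nu)$ under which $\gamma(t)$ has law $\mu$ for every $t$ and $(\gamma(0),\gamma(1))$ has law $\eta$. Its \emph{action} is
\[
 \mathcal A(q)=\int\!\!\int_0^1|\dot\gamma(t)|^2\dd t\dd q(\gamma).
\]
If $\mu$ is the normalised volume on a convex body, this is Brenier's model of a fluid in that body. Such a measure is log-concave. Our main result is the following.

\begin{thm}\label{thm:main}
There is an absolute constant $C_0$ with the following property. For every $\nu\ge1$, every log-concave probability measure $\mu$ on $\R^\nu$ and every coupling $\eta$ of $\mu$, there is a generalised incompressible flow $q$ for $\eta$ with
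\[
 \mathcal A(q)\le C_0^2\int|x-y|^2\dd\eta(x,y).
\]
\end{thm}

In the cube, an approximation theorem of Shnirelman turns generalised flows into smooth ones. This gives the following strengthening of Theorem \ref{thm:SZ}.

\begin{coro}[Dimension-free Shnirelman inequality]\label{coro:main}
For all $\nu\ge3$ and all $f,g\in\Dcal([0,1]^\nu)$,
\[
 \|f-g\|_{L^2}\le\dist_{\Dcal([0,1]^\nu)}(f,g)\le C_0\|f-g\|_{L^2}.
\]
\end{coro}

No constant smaller than $\pi/2$ works in either statement (Remark \ref{rem:lower}), so both are optimal up to an absolute factor. We do not determine the best constant, and our $C_0$ is very large. We also treat only the $L^2$ norm, whereas \cite{SZ1} covers all $L^p$ norms with constants depending on $\nu$.

\subsection*{Outline}
Section \ref{sec:ideas} explains the strategy and relates it to earlier work. Section \ref{sec:loc} contains the main estimate: up to a small error, every coupling splits into blocks of scales. Section \ref{sec:gauss} constructs the flow for the Gaussian measure. Section \ref{sec:general} uses the Gaussian case to treat all log-concave measures. Corollary \ref{coro:main} is proved in Section \ref{sec:diffeo}.

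\section{Key ideas \& comparison to other approaches}\label{sec:ideas}

\subsection{A probabilistic setting}\label{ss:setting}
We regard a coupling as a pair $(X,Y)$ of random vectors with law $\mu$, and we write $\|\cdot\|$ for the $L^2$ norm of a random vector. The probability space is enlarged by independent random variables whenever needed.

\begin{definition}
A \emph{flow of speed $v$} from $X$ to $Y$ is a family $(Z_t)_{t\in[0,1]}$ of random vectors with law $\mu$ such that $Z_0=X$, $Z_1=Y$ and $\|Z_t-Z_s\|\le v|t-s|$ for all $s,t$.
\end{definition}

We use three standard facts.
\begin{enumerate}
\item[(F1)] A Lipschitz curve in $L^2$ is the integral of its derivative. Hence a flow of speed $v$ has a version whose law is a generalised incompressible flow of action at most $v^2$.
\item[(F2)] Laws of flows with bounded speeds and tight initial laws are tight on $C([0,1];\R^\nu)$. The speed bound and the laws of $Z_t$ and $(Z_0,Z_1)$ pass to weak limits.
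\item[(F3)] Suppose that every coupling of $\mu$ admits a flow of speed $C\|X-Y\|$. By (F2), the laws of these flows form non-empty compact sets with a closed graph in $\eta$, so one can be selected as a Borel function of $\eta$. After disintegrating it with respect to the endpoints, we may apply the statement conditionally on a $\sigma$-field, at the price of one additional independent uniform variable.
\end{enumerate}

\subsection{A construction via blocks of scales}
This subsection is informal. The segment $(1-t)X+tY$ is too concentrated to have law $\mu$. One may smooth it by Gaussian noise and transport it back to $\mu$. However, isotropic noise of variance $s$ displaces particles by $\sqrt{\nu s}$, and this is where the dimension enters.

Our flow uses noise that is already present. A Gaussian vector is a sum of independent increments, ordered from coarse to fine scales, which we group into blocks of bounded length on a logarithmic scale. Suppose that $X$ and $Y$ have such decompositions in one common filtration, and that they share the last increment of every block. The shared increment then provides the smoothing for its block at no cost. All blocks can be moved at the same time, and their velocities are orthogonal martingale differences. The total speed is therefore bounded independently of the number of blocks.

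A general coupling has no such decomposition. The main point is that it lies within distance $\frac15\|X-Y\|$ of one that does. To see this, we observe both $X$ and $Y$ through Gaussian noise, with precisions $\tau$ and $\sigma$. Each monotone route in the $(\tau,\sigma)$-plane produces a random vector with law exactly $\mu$. This vector is close to $Y$ if $\sigma\gg\tau$ at most of the scales that carry energy. The mirror route gives a vector close to $X$. The two routes meet on the diagonal at the end of each block, and an averaging argument places the meetings where there is little energy. The remaining error is removed by iteration.

\subsection{Differences to previous approaches}
\subsubsection*{Generalised flows and networks}
Spreading particles and then correcting the density is the idea behind \cite{Sh2}. The proofs in \cite{SZ1,SZ2} instead discretise the cube and send the fluid through pipes along a grid. In \cite{SZ1} the construction is repeated $K^\nu$ times with $K>10^3$. We use no spatial discretisation, and Theorem \ref{thm:SZ} is not needed in our proof. A local comparison of the two distances, on normal neighbourhoods in groups of Sobolev diffeomorphisms, is given in \cite{DHM}. Geodesics between couplings with non-compact marginals are studied in \cite{ChP}.

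\subsubsection*{Stochastic localisation}
Our tools come from high-dimensional convexity. Stochastic localisation is due to Eldan \cite{E}, and we use its description by noisy observations \cite{EM}. It was used to bound Wasserstein distances in \cite{EMZ} and to transport Brownian motion onto $\mu$ in \cite{MS}. The contraction of two localisations driven by the same noise is the parallel coupling of Klartag and Lehec \cite{KL}. Lemma \ref{lem:entropy} is a form of F\"ollmer's entropy formula \cite{L}. Its combination with a monotone drift is familiar from work on the logarithmic Sobolev inequality \cite{L,ELS}. Lemma \ref{lem:block} rests on Caffarelli's contraction theorem \cite{C}, and is related to the projections in convex order of \cite{GJ}. To our knowledge, the two-parameter localisation of a coupling and the estimates along routes are new.

\subsection{Convexity and the best constant}
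Without convexity there is no uniform constant. If two small balls on opposite sides of a long thin slit are exchanged, their particles have to travel around the slit. For convex vessels two questions remain.

\medskip
\textbf{Open Problem 1.} Does Theorem \ref{thm:main} hold with $C_0=\pi/2$?

\medskip
\textbf{Open Problem 2.} Does its $L^p$ analogue hold with a constant depending only on $p$?

\subsection*{General Notation}
\begin{itemize}
\item $(X,Y)$ is a coupling of $\mu$, $D=Y-X$ and $r=\|D\|$. We may assume $r>0$.
\item $t\in[0,1]$ is physical time. The parameters $\tau,\sigma,u\ge0$ are precisions, and they serve as the time of all stochastic processes.
\item $\I$ is the identity matrix, and $C$ is an absolute constant that may change from line to line.
\end{itemize}

\section{The localisation of a coupling}\label{sec:loc}

In this section $\mu$ is either the standard Gaussian measure or a compactly supported log-concave measure.

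\subsection{Localisation of one measure}
Set
\[
 \Lambda_u(h)=\log\int e^{h\cdot x-u|x|^2/2}\dd\mu(x),\qquad a_u=\nabla\Lambda_u,\qquad A_u=\nabla^2\Lambda_u .
\]
The matrix $A_u(h)$ is the covariance of a tilt of $\mu$, so it is bounded uniformly in $(u,h)$. By the Brascamp--Lieb inequality \cite{BL},
\begin{equation}\label{eq:BL}
 0\le A_u\le u^{-1}\I .
\end{equation}
This is the only consequence of log-concavity that we use. The function $e^{\Lambda}$ solves the backward heat equation. Let $W$ be a Brownian motion and $\mathrm dh=b\dd u+\mathrm dW$, $h_0=0$, where $b$ is adapted and bounded in $L^2$. It\^o's formula gives
\begin{align}
 \E\Lambda_u(h_u)&=\tfrac12\int_0^u\big(\|b_v\|^2-\|b_v-a_v(h_v)\|^2\big)\dd v,\label{eq:ito1}\\
 \mathrm d\,a_u(h_u)&=A_u(h_u)\big(b_u-a_u(h_u)\big)\dd u+A_u(h_u)\dd W_u.\label{eq:ito2}
\end{align}
The \emph{localisation driven by $W$} is the unique solution of
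\[
 \mathrm dg_u=a_u(g_u)\dd u+\mathrm dW_u,\qquad g_0=0 .
\]
It has the law of $(uZ+B_u)_{u\ge0}$, where $Z\sim\mu$ and $B$ is an independent Brownian motion \cite{EM,KL}. In particular,
\[
 Z(W):=\lim_{u\to\infty}g_u/u
\]
exists and has law $\mu$. The process $a_u(g_u)$ is a martingale which converges to $Z(W)$ in $L^2$. Moreover, $g$ is a Markov process whose bridges are Brownian bridges.

\subsection{Two observations and routes}
Let $B,B'$ be independent Brownian motions, independent of the coupling $(X,Y)\sim\eta$, and put
\[
 \theta_\tau=\tau X+B_\tau,\qquad\theta'_\sigma=\sigma Y+B'_\sigma .
\]
Let $\F_{\tau,\sigma}$ be generated by $\theta$ up to $\tau$ and by $\theta'$ up to $\sigma$. A hat denotes conditional expectation given $\F_{\tau,\sigma}$. We abbreviate
\[
 u=\tau+\sigma,\qquad h=\theta_\tau+\theta'_\sigma,\qquad a=a_u(h),\qquad E(\tau,\sigma)=\|\hat D\|^2 .
\]
The function $E$ is non-decreasing in each variable, $E(0,0)=0$ and $E\le r^2$. By Bayes' formula, $(\hat X,\hat Y)$ is the gradient in $(\theta,\theta')$ of
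\[
 \Lambda^\eta=\log\int e^{\theta\cdot x+\theta'\cdot y-\tau|x|^2/2-\sigma|y|^2/2}\dd\eta(x,y).
\]

\begin{definition}
A \emph{route} is a curve $u\mapsto(\tau(u),\sigma(u))$, $u\ge0$, with non-negative, non-decreasing components and $\tau(u)+\sigma(u)=u$. We write $\alpha=\tau'\in[0,1]$.
\end{definition}

Along a route, $\theta-\int\hat X\dd\tau$ and $\theta'-\int\hat Y\dd\sigma$ are orthogonal continuous martingales for $\F_{\tau(u),\sigma(u)}$. Their brackets are $\tau\I$ and $\sigma\I$. By L\'evy's theorem their sum $W$ is a Brownian motion in this filtration, which we call the \emph{innovation} of the route. Thus
\begin{equation}\label{eq:innov}
 \mathrm dh=b\dd u+\mathrm dW,\qquad b=\alpha\hat X+(1-\alpha)\hat Y=\hat Y-\alpha\hat D .
\end{equation}
Finally, let
\[
 K(\tau,\sigma)=\E\big[\Lambda^\eta-\Lambda_u(h)\big].
\]
This is the relative entropy of the law of $(\theta_\tau,\theta'_\sigma)$ with respect to its law for the trivial coupling $Y=X$.

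\begin{lemma}\label{lem:entropy}
We have $0\le2K(\tau,\sigma)\le\min(\tau,\sigma)\,r^2$. Along every route,
\begin{align*}
 2K(\tau(u),\sigma(u))&=\int_0^u\big(\alpha\|\hat X-a\|^2+(1-\alpha)\|\hat Y-a\|^2\big)\dd v\\
 &=\int_0^u\big(\|b-a\|^2+\alpha(1-\alpha)E\big)\dd v .
\end{align*}
\end{lemma}

\begin{proof}
The two laws are mixtures, over $(x,y)\sim\eta$, of Gaussians with the same covariance and with means $(\tau x,\sigma y)$ and $(\tau x,\sigma x)$. Joint convexity of relative entropy gives $2K\le\sigma r^2$. By symmetry $2K\le\tau r^2$.

As in \eqref{eq:ito1}, It\^o's formula gives $2\E\Lambda^\eta=\int_0^u(\alpha\|\hat X\|^2+(1-\alpha)\|\hat Y\|^2)\dd v$. Subtracting twice \eqref{eq:ito1} and expanding the squares yields both identities.
\end{proof}

\subsection{The energy at each scale}
For $\tau,\sigma>0$ put
\[
 \omega=\frac{\tau\sigma}{\tau+\sigma},\qquad\kappa=\frac{2K}{\omega}.
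\]
By Lemma \ref{lem:entropy}, $0\le\kappa\le2r^2$. The next lemma shows that $\kappa$ exceeds $E$ only by an amount that is summable over all scales.

\begin{lemma}\label{lem:kappa}
The function $\kappa$ is non-decreasing in each variable, and
\[
 \int_0^\infty(\kappa-E)_+(\tau,\tau)\,\frac{\mathrm d\tau}{\tau}\le Cr^2 .
\]
\end{lemma}

\begin{proof}
Let $N=\tau\hat X+\sigma\hat Y-ua$ and
\[
 V=\frac u\tau(\hat Y-a)=\hat D+\frac N\tau,\qquad V^*=\frac u\sigma(a-\hat X)=\hat D-\frac N\sigma .
\]

\emph{Step 1: monotonicity.} Fix $\tau$ and let $\sigma$ increase, so that $b=\hat Y$. By \eqref{eq:ito2},
\[
 \mathrm dV=HV\,\frac{\mathrm d\sigma}{u}+\mathrm d\mathcal M,\qquad H=\I-uA_u(h),
\]
where $\mathcal M$ is a square-integrable martingale. By \eqref{eq:BL} we have $0\le H\le\I$. Put $U=\|V\|^2$. For $\sigma_1\le\sigma_2$,
\begin{equation}\label{eq:U}
 U(\tau,\sigma_2)-U(\tau,\sigma_1)=2\,\E\int_{\sigma_1}^{\sigma_2}V\cdot HV\,\frac{\mathrm d\sigma}{u}+\|\mathcal M_{\sigma_2}-\mathcal M_{\sigma_1}\|^2\ge0 .
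\end{equation}
Lemma \ref{lem:entropy} gives $K(\tau,0)=0$ and $\partial_\sigma(2K)=\tau^2u^{-2}U=U\,\partial_\sigma\omega$. Hence $\kappa(\tau,\sigma)$ is the average of the non-decreasing function $U(\tau,\cdot)$ over $[0,\sigma]$ with respect to $\mathrm d\omega$. It follows that $\kappa$ is non-decreasing in $\sigma$ and that $\kappa\le U$. By symmetry, $\kappa$ is non-decreasing in $\tau$ and $\kappa\le\|V^*\|^2$.

\emph{Step 2: increments.} Let $0<\sigma_1\le\sigma\le2\tau$. The interval $[\sigma,2\sigma]$ carries the fraction $\frac{\tau}{2(\tau+\sigma)}\ge\frac16$ of the $\mathrm d\omega$-mass of $[0,2\sigma]$. Therefore
\begin{equation}\label{eq:Ukappa}
 U(\tau,\sigma)\le\kappa(\tau,\sigma)+6\big[\kappa(\tau,2\sigma)-\kappa(\tau,\sigma)\big].
\end{equation}
We have $|HV|^2\le V\cdot HV$ and $\int_{\sigma_1}^\sigma\mathrm d\sigma/u\le2$. The Cauchy--Schwarz inequality, \eqref{eq:U} and \eqref{eq:Ukappa} then give
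\begin{equation}\label{eq:Vincr}
 \|V(\tau,\sigma)-V(\tau,\sigma_1)\|^2\le2\big[U(\tau,\sigma)-U(\tau,\sigma_1)\big]\le12\big[\kappa(\tau,2\sigma)-\kappa(\tau,\sigma_1)\big].
\end{equation}
The mirror statements hold for $V^*$.

\emph{Step 3: the diagonal.} Let $y(\tau)=\|N(\tau,\tau)\|/\tau$. On the diagonal,
\begin{equation}\label{eq:diag}
 \kappa\le\tfrac12\big(\|V\|^2+\|V^*\|^2\big)=E+y^2 .
\end{equation}
By \eqref{eq:Ukappa}, the middle term is bounded, and hence so is $y$. Put
\[
 \vartheta(\tau)=(\kappa+E)(4\tau,4\tau)-(\kappa+E)(\tau,\tau).
\]
Since $\kappa+E$ is monotone with values in $[0,3r^2]$, we have $\int_0^\infty\vartheta\dd\tau/\tau\le Cr^2$.

From $(\tau,\tau)$ to $(\tau,2\tau)$, the increment of $N$ is $\tau$ times that of $V-\hat D$. From $(\tau,2\tau)$ to $(2\tau,2\tau)$, it is $2\tau$ times that of $\hat D-V^*$. By \eqref{eq:Vincr} and the martingale property of $\hat D$, both increments have norm at most $C\tau\sqrt{\vartheta(\tau)}$. Thus
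\[
 y(2\tau)\le\tfrac12y(\tau)+C\sqrt{\vartheta(\tau)} .
\]
As $y$ is bounded, iteration gives $y(\tau)\le C\sum_{j\ge1}2^{-j}\sqrt{\vartheta(2^{-j}\tau)}$. By Minkowski's inequality, $\int_0^\infty y^2\dd\tau/\tau\le Cr^2$. The lemma now follows from \eqref{eq:diag}.
\end{proof}

\subsection{The error along a route}
The innovation of any route produces a vector $Z(W)$ with law $\mu$. We now estimate its distance from $Y$.

\begin{lemma}\label{lem:route}
Consider a route with $\tau(u)=\beta(u)u$. Assume that $0<\beta\le\frac12$ and that $\beta(u)\le\beta(w)\sqrt{u/w}$ for $w\le u$. Then its innovation $W$ satisfies
\[
 \|Z(W)-Y\|^2\le4\int_0^\infty\beta\,(\kappa-E)_+\frac{\mathrm du}{u}+20\int_0^\infty\beta\dd E ,
\]
where $\kappa$ and $E$ are evaluated along the route.
\end{lemma}

\begin{proof}
Let $g$ be the localisation driven by $W$, and put
\begin{equation}\label{eq:pf}
 p_u=a_u(g_u)-\hat Y_u,\qquad f_u=a_u(g_u)-b_u=p_u+\alpha\hat D_u .
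\end{equation}
Then $g_u-h_u=\int_0^uf\dd v$. Both $p$ and $\hat D$ are martingales starting at $0$. Since $\sigma(u)\to\infty$, we have $p_u\to Z(W)-Y$ in $L^2$.

\emph{Step 1: convexity.} By \eqref{eq:BL},
\[
 \Lambda_u(h_u)\le\Lambda_u(g_u)+a_u(g_u)\cdot(h_u-g_u)+\frac{|h_u-g_u|^2}{2u}.
\]
We take expectations and apply \eqref{eq:ito1} to both $h$ and $g$. As $a_u(g_u)$ is a martingale, the middle term on the right has expectation $-\int_0^u\E[a_v(g_v)\cdot f_v]\dd v$. Rearranging and using Lemma \ref{lem:entropy}, we obtain
\begin{equation}\label{eq:key}
 \int_0^u\|f\|^2\dd v-\frac1u\Big\|\int_0^uf\dd v\Big\|^2\le\int_0^u\|b-a\|^2\dd v=\omega\kappa-\int_0^u\alpha(1-\alpha)E\dd v .
\end{equation}

\emph{Step 2: expansion in martingale increments.} Let $P(w)=\|p_w\|^2$ and $R(w)=\E[p_w\cdot\hat D_w]$. For fixed $u$ write $\Delta=\tau(u)-\tau(w)$. Then
\[
 \int_0^uf\dd v=\int_0^u\big((u-w)\dd p_w+\Delta\dd\hat D_w\big),
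\]
and orthogonality of increments gives
\begin{align*}
 \Big\|\int_0^uf\dd v\Big\|^2&=\int_0^u\big((u-w)^2\dd P+2(u-w)\Delta\dd R+\Delta^2\dd E\big),\\
 \int_0^u\big(\|f\|^2+\alpha(1-\alpha)E\big)\dd v&=\int_0^u\big((u-w)\dd P+2\Delta\dd R+\Delta\dd E\big).
\end{align*}
Hence \eqref{eq:key} becomes
\[
 \int_0^u\Big(\frac{w(u-w)}{u}\dd P+\frac{2w\Delta}{u}\dd R\Big)\le\omega(\kappa-E)+\int_0^u\Big(\omega-\Delta+\frac{\Delta^2}{u}\Big)\dd E,
\]
where $\omega$ and $\kappa-E$ are evaluated at $u$.

Since $\omega=\tau(u)-\tau(u)^2/u$ and $0\le\Delta\le\tau(u)$, the last integrand is at most $\tau(w)$. By Cauchy--Schwarz, $2|\mathrm dR|\le\frac12\mathrm dP+2\,\mathrm dE$. Using also $\Delta\le u-w$ and $\omega\le\tau(u)$, we arrive at
\[
 \frac12\int_0^u\frac{w(u-w)}{u}\dd P(w)\le u\beta(u)(\kappa-E)_++\int_0^u\big(w\beta(w)+2w\beta(u)\big)\dd E(w).
\]

\emph{Step 3: summation over scales.} Integrate this against $\mathrm du/u^2$ on $(0,\infty)$. As $\int_w^\infty w(u-w)u^{-3}\dd u=\frac12$, the left side becomes $\frac14\|Z(W)-Y\|^2$. On the right, the coefficient of $\mathrm dE(w)$ becomes
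\[
 \beta(w)+2w\int_w^\infty\frac{\beta(u)}{u^2}\dd u\le5\beta(w).\qedhere
\]
\end{proof}

\subsection{Choice of the routes}

\begin{prop}\label{prop:routes}
There is an absolute constant $L\ge2$ with the following property. For every coupling there are numbers $u_k=e^{kL}u_0>0$, $0\le k\le n$, and two routes with innovations $W^X$ and $W^Y$, such that:
\begin{enumerate}
\item[(i)] both routes run on the diagonal $\tau=\sigma$ for $u$ in $[0,u_0]$, in $[u_k/e,u_k]$ for $1\le k\le n$, and in $[u_n,\infty)$;
\item[(ii)] $Z^X=Z(W^X)$ and $Z^Y=Z(W^Y)$ satisfy $\|Z^X-X\|\le r/5$ and $\|Z^Y-Y\|\le r/5$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the variable $\ell=\log u$. Let $\bar\kappa(\ell)$ and $\bar E(\ell)$ be the values of $\kappa$ and $E$ at $(e^\ell/2,e^\ell/2)$. By Lemma \ref{lem:kappa}, the measure
\[
 \mathfrak m=\mathrm d\bar E+(\bar\kappa-\bar E)_+\dd\ell
\]
on $\R$ has mass at most $Cr^2$.

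Given a closed non-empty set $S\subset\R$, let $\rho(\ell)=\dist(\ell,S)$ and $\beta=\frac12e^{-\rho/2}$. Then $\tau=\beta u$ has derivative in $[\beta/2,3\beta/2]\subset[0,1]$. It therefore defines a route, which satisfies the assumptions of Lemma \ref{lem:route} and lies on the diagonal for $\ell\in S$. This will be the route for $Y$. We claim that
\begin{equation}\label{eq:claim}
 \|Z^Y-Y\|^2\le C\int e^{-\rho/6}\dd\mathfrak m .
\end{equation}

Along the route, $\frac12e^{\ell-\rho/2}=\tau\le\sigma\le\frac12e^{\ell+1}$. By monotonicity,
\[
 \bar E(\ell-\rho(\ell)/2)\le E\le\bar E(\ell+1),\qquad\kappa\le\bar\kappa(\ell+1).
\]
Put $\Xi(\ell)=\bar E(\ell+2)-\bar E(\ell-\rho(\ell)/2)$. Then $(\kappa-E)_+\le(\bar\kappa-\bar E)_+(\ell+1)+\Xi(\ell)$. Also, the increment of $E$ along the route between $\ell$ and $\ell+1$ is at most $\Xi(\ell)$. Since $\rho$ is $1$-Lipschitz, this gives $\int\beta\dd E\le C\int\beta\,\Xi\dd\ell$. So Lemma \ref{lem:route} yields
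\[
 \|Z^Y-Y\|^2\le C\int e^{-\rho/2}(\bar\kappa-\bar E)_+\dd\ell+C\int e^{-\rho/2}\,\Xi\dd\ell .
\]
If $\ell-\rho(\ell)/2\le\ell'\le\ell+2$, then $|\ell-\ell'|\le\frac12\rho(\ell)+2$ and $\rho(\ell')\le\frac32\rho(\ell)+2$. Hence
\[
 e^{-\rho(\ell)/2}\le Ce^{-\rho(\ell')/6}e^{-|\ell-\ell'|/2}.
\]
By Fubini's theorem, $\int e^{-\rho/2}\Xi\dd\ell\le C\int e^{-\rho/6}\dd\bar E$, which proves \eqref{eq:claim}.

For $X$ we take the mirror route $\sigma=\beta u$. The measure $\mathfrak m$ does not change when $X$ and $Y$ are exchanged, so \eqref{eq:claim} also bounds $\|Z^X-X\|^2$.

It remains to choose $S$. Let $S_s=s+L\mathbb Z+[-1,0]$. For every $\ell$, the average of $e^{-\dist(\ell,S_s)/6}$ over $s\in[0,L]$ is at most $13/L$. So for some $s$ the right side of \eqref{eq:claim} with $S=S_s$ is at most $Cr^2/L$. Fix $L$ so large that this is less than $r^2/25$. By dominated convergence, the bound persists for
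\[
 S=S_s\cup(-\infty,s-jL]\cup[s+jL,\infty)
\]
if $j\in\mathbb N$ is large. We take $u_0=e^{s-jL}$ and $n=2j$.
\end{proof}

From now on $L$ is fixed. We call $I_k=[u_{k-1},u_k]$ the $k$-th \emph{block} and write $\F_k=\F_{u_k/2,u_k/2}$. On $I_k$, the increments of each of $W^X$ and $W^Y$ are $\F_k$-measurable and independent of $\F_{k-1}$. By \eqref{eq:innov}, the increments of $W^X$ and $W^Y$ agree on each of the intervals in (i). We denote them there by $\mathrm dW$.

\section{Flows for the Gaussian measure}\label{sec:gauss}

\subsection{Approximate endpoints suffice}

\begin{lemma}\label{lem:iterate}
Let $C_1\ge1$. Suppose that for every coupling $(X,Y)$ of $\mu$ there is a flow of speed $C_1r$ from some $X'$ to some $Y'$, where $\|X-X'\|\le r/4$ and $\|Y-Y'\|\le r/4$. Then every coupling of $\mu$ admits a flow of speed $3C_1r$.
\end{lemma}

\begin{proof}
Run the given flow during $[\frac13,\frac23]$. Repeat the procedure with $(X,X')$ on $[0,\frac13]$ and with $(Y',Y)$ on $[\frac23,1]$, and so on. In generation $j\ge0$, a pair at distance at most $4^{-j}r$ is assigned an interval of length $3^{-j}$. The flow on the middle third of that interval has speed at most $3^{j+1}4^{-j}C_1r\le3C_1r$.

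If we stop at generation $j$ and fill the gaps by linear interpolation, the speed in the gaps is at most $(3/4)^jr$. So the curve, which is defined on a dense set of times, is $3C_1r$-Lipschitz in $L^2$. Its continuous extension has law $\mu$ at every time.
\end{proof}

\subsection{The flow inside one block}
We use Caffarelli's contraction theorem \cite{C} in the form of \cite[Theorem 1]{CP}. Let $e^{-\Phi}$ be a smooth probability density with $\nabla^2\Phi\le s^{-1}\I$. Then the Brenier map from $e^{-\Phi}$ to $\mathcal N(0,s'\I)$ is $\sqrt{s'/s}$-Lipschitz.

\begin{lemma}\label{lem:block}
Let $0<s<s'$. Let $(\xi_0,\xi_1)$ be any coupling of $\mathcal N(0,(s'-s)\I)$, and let $G\sim\mathcal N(0,s\I)$ be independent of it. Put $\xi_t=(1-t)\xi_0+t\xi_1$, and let $\nabla\phi_t$ be the Brenier map from the law of $\xi_t+G$ to $\mathcal N(0,s'\I)$. Then $\zeta_t=\nabla\phi_t(\xi_t+G)$ is a flow of speed $\sqrt{s'/s}\,\|\xi_1-\xi_0\|$ from $\xi_0+G$ to $\xi_1+G$.
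\end{lemma}

\begin{proof}
For $t\in\{0,1\}$ the Brenier map is the identity. For every $t$, the density of $\xi_t+G$ is $e^{-|x|^2/2s}$ times a smooth log-convex function. So $\nabla\phi_t$ is $\lambda$-Lipschitz with $\lambda=\sqrt{s'/s}$, and the Legendre transform $\phi_t^*$ is $\lambda^{-1}$-strongly convex. This gives
\[
 \phi_t^*(\zeta_{t'})\ge\phi_t^*(\zeta_t)+(\xi_t+G)\cdot(\zeta_{t'}-\zeta_t)+\frac{|\zeta_{t'}-\zeta_t|^2}{2\lambda}.
\]
The variable $\phi^*_t(\zeta_t)=(\xi_t+G)\cdot\zeta_t-\phi_t(\xi_t+G)$ is integrable, and $\zeta_{t'}$ has the same law as $\zeta_t$. So the terms with $\phi_t^*$ cancel in expectation. Adding the same inequality with $t$ and $t'$ exchanged, we get
\[
 \|\zeta_t-\zeta_{t'}\|^2\le\lambda\,\E\big[(\xi_t-\xi_{t'})\cdot(\zeta_t-\zeta_{t'})\big].
\]
The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\subsection{Moving all blocks at once}

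\begin{thm}\label{thm:gauss}
In any dimension, every coupling of the standard Gaussian measure admits a flow of speed $C_{\mathrm G}r$, where $C_{\mathrm G}=5e^{L/2}$.
\end{thm}

\begin{proof}
Here $a_u(h)=h/(1+u)$, so $Z(W)=\int_0^\infty\mathrm dW_u/(1+u)$ by \eqref{eq:ito2}. Take the routes of Proposition \ref{prop:routes}. For $1\le k\le n$ set
\[
 \xi_k^X=\int_{u_{k-1}}^{u_k/e}\frac{\mathrm dW^X}{1+u},\qquad\xi_k^Y=\int_{u_{k-1}}^{u_k/e}\frac{\mathrm dW^Y}{1+u},\qquad G_k=\int_{u_k/e}^{u_k}\frac{\mathrm dW}{1+u}.
\]
Let $G_0$ and $G_\infty$ be the corresponding integrals over $[0,u_0]$ and $[u_n,\infty)$.

Both routes pass through the same point at $u=u_k/e$. Hence $G_k$ is independent of $\F_{k-1}\vee\sigma(\xi_k^X,\xi_k^Y)$. Given $\F_{k-1}$, the pair $(\xi^X_k,\xi^Y_k)$ is a coupling of an isotropic Gaussian. The variances $s_k$ of $G_k$ and $s_k'$ of $\xi_k^X+G_k$ satisfy
\[
 \frac{s'_k}{s_k}=\frac{u_k-u_{k-1}}{u_k-u_k/e}\cdot\frac{1+u_k/e}{1+u_{k-1}}\le\frac{e^{L-1}}{1-1/e}\le e^L .
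\]
Apply Lemma \ref{lem:block} conditionally on $\F_{k-1}$. This is legitimate because Brenier maps depend measurably on the source measure. We obtain $\F_k$-measurable vectors $\zeta_{k,t}\sim\mathcal N(0,s_k'\I)$, each of which is independent of $\F_{k-1}$. Therefore
\[
 Z_t=G_0+\sum_{k=1}^n\zeta_{k,t}+G_\infty
\]
is standard Gaussian for every $t$, with $Z_0=Z^X$ and $Z_1=Z^Y$. Both $\zeta_{k,t}-\zeta_{k,t'}$ and $\xi^Y_k-\xi^X_k$ are martingale differences in $k$. So
\[
 \|Z_t-Z_{t'}\|^2\le e^L|t-t'|^2\sum_k\|\xi_k^Y-\xi_k^X\|^2=e^L|t-t'|^2\|Z^Y-Z^X\|^2 .
\]
Since $\|Z^Y-Z^X\|\le\frac75r$, Lemma \ref{lem:iterate} applies with $C_1=\frac75e^{L/2}$.
\end{proof}

\section{Construction of the flow for log-concave measures}\label{sec:general}

Let $\mu$ be log-concave with compact support, and take the routes of Proposition \ref{prop:routes}. We will move the driving Brownian motions by Theorem \ref{thm:gauss}, block by block. Inside a block $W^X$ and $W^Y$ are far apart, so we first replace them by two Brownian motions that are close.

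\subsection{Adaptation of the driving noise}
Let $\mathsf b_1,\dots,\mathsf b_n$ be independent Brownian bridges on $I_1,\dots,I_n$, independent of everything so far. Put $\G_k=\F_k\vee\sigma(\mathsf b_1,\dots,\mathsf b_k)$.

\begin{lemma}\label{lem:bridge}
There are Brownian motions $w^X,w^Y$ with $Z(w^X)=Z^X$ and $Z(w^Y)=Z^Y$ such that:
\begin{enumerate}
\item[(i)] outside $[u_0,u_n]$ both have the increments $\mathrm dW$;
\item[(ii)] the increments of each of them on $I_k$ are $\G_k$-measurable and independent of $\G_{k-1}$;
\item[(iii)] $w^Y-w^X$ is absolutely continuous, and
\[
 \sum_{k=1}^n\frac1{u_k}\int_{I_k}\Big\|\frac{\mathrm d}{\mathrm du}(w^Y-w^X)\Big\|^2\dd u\le72\,r^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g^X,g^Y$ be the localisations driven by $W^X,W^Y$. On each $I_k$, replace each of them by the linear interpolation of its values at $u_{k-1}$ and $u_k$, plus the common bridge $\mathsf b_k$. Call the results $\tilde g^X$ and $\tilde g^Y$. The bridges of a localisation are Brownian. So, given $\G_{k-1}$, each new process is still a localisation on $I_k$. Hence
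\[
 w^X_u=\tilde g^X_u-\int_0^ua_v(\tilde g_v^X)\dd v
\]
and the analogous process $w^Y$ are Brownian motions. They have the stated values of $Z$ and satisfy (i) and (ii).

Put $\delta_u=\tilde g_u^Y-\tilde g_u^X$ and $\pi_u=a_u(\tilde g^Y_u)-a_u(\tilde g^X_u)$. On $I_k$ the function $\delta$ is affine, with some slope $c_k$. There we define
\[
 x_u=\pi_u-\pi_{u_{k-1}},\qquad y_k=c_k-\pi_{u_{k-1}} .
\]
Then $\frac{\mathrm d}{\mathrm du}(w^Y-w^X)=y_k-x_u$ on $I_k$. Both $x_u$ and $y_k$ have mean zero given $\G_{k-1}$, since $a_u$ is a martingale along each localisation.

\emph{Step 1: the slopes.} Let $p^Y$ and $f^Y=p^Y+\alpha\hat D$ be as in \eqref{eq:pf}. Let $p^X$ and $f^X=p^X-\alpha\hat D$ be their counterparts along the mirror route. The two routes have the same value of $h$ at every $u_k$. Therefore $c_k$ is the average of $f^Y-f^X$ over $I_k$.

Subtract from $c_k$ its conditional mean given $\F_{k-1}$, and recall that $p^X$, $p^Y$ and $\hat D$ are martingales along the respective routes. This gives
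\[
 \|y_k\|\le\|p^Y_{u_k}-p^Y_{u_{k-1}}\|+\|p^X_{u_k}-p^X_{u_{k-1}}\|+2\|\hat D_{u_k}-\hat D_{u_{k-1}}\| .
\]
By orthogonality of increments, $\sum_k\|y_k\|^2\le(\frac r5+\frac r5+2r)^2\le9r^2$.

\emph{Step 2: the drifts.} By \eqref{eq:BL} we have $\pi_u\cdot\delta_u\ge u|\pi_u|^2$. Thus
\[
 J(u):=\E[\pi_u\cdot\delta_u]-u\|\pi_u\|^2\ge0,\qquad J(u_0)=0 .
\]
For $u\in I_k$, insert $\pi_u=\pi_{u_{k-1}}+x_u$ and $\delta_u=\delta_{u_{k-1}}+(u-u_{k-1})(\pi_{u_{k-1}}+y_k)$. We find
\[
 J(u)=J(u_{k-1})+(u-u_{k-1})\E[x_u\cdot y_k]-u\|x_u\|^2\le J(u_{k-1})+\tfrac u2\big(\|y_k\|^2-\|x_u\|^2\big).
\]
With $j_k=J(u_k)/u_k$, this shows
\[
 j_k\le e^{-L}j_{k-1}+\tfrac12\|y_k\|^2,\qquad\|x_u\|^2\le\|y_k\|^2+2j_{k-1}.
\]
The first inequality gives $\sum_kj_k\le\sum_k\|y_k\|^2\le9r^2$. The second gives $\|y_k-x_u\|^2\le4\|y_k\|^2+4j_{k-1}$ on $I_k$. Summing over $k$ proves (iii).
\end{proof}

\subsection{Perturbations of the noise}
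The map $w\mapsto Z(w)$ is not linear. Nevertheless, perturbations in different blocks still add up in square.

\begin{lemma}\label{lem:stable}
Let $w,w'$ be Brownian motions such that $w=w'$ on $[0,u_0]$ and $w-w'$ is constant on $[u_n,\infty)$.
\begin{enumerate}
\item[(i)] We have $|Z(w)-Z(w')|\le u_0^{-1}\sup_u|w_u-w'_u|$.
\item[(ii)] Let $(\Hc_k)$ be a filtration such that $w$ and $w'$ up to $u_k$ are $\Hc_k$-measurable. Suppose that $w-w'$ is absolutely continuous with a square-integrable derivative $z$, and that $\E[z_u\,|\,\Hc_{k-1}]=0$ on $I_k$. Then
\[
 \|Z(w)-Z(w')\|^2\le\Big(2+\frac L2\Big)\sum_{k=1}^n\frac1{u_{k-1}}\int_{I_k}\|z_u\|^2\dd u .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g,g'$ be the two localisations, and put $\varepsilon_u=(g_u-g'_u)/u$. By \eqref{eq:BL},
\[
 a_u(g_u)-a_u(g'_u)=(\I-H_u)\varepsilon_u
\]
with a symmetric matrix $0\le H_u\le\I$. For $u\ge u_n$ we have $u\dot\varepsilon=-H\varepsilon$. So $|Z(w)-Z(w')|=\lim|\varepsilon_u|\le|\varepsilon_{u_n}|$. As $a_u$ is $u^{-1}$-Lipschitz, Gronwall's lemma on $[u_0,u_n]$ gives (i).

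In case (ii), $u\dot\varepsilon=-H\varepsilon+z$ and $\varepsilon_{u_0}=0$. Put
\[
 Q_k=\int_{I_k}\varepsilon\cdot H\varepsilon\,\frac{\mathrm du}{u},\qquad T_k=\int_{I_k}|z|\,\frac{\mathrm du}{u}.
\]
Since $|H\varepsilon|^2\le\varepsilon\cdot H\varepsilon$ and $\int_{I_k}\mathrm du/u=L$, we have $|\varepsilon_u-\varepsilon_{u_{k-1}}|\le\sqrt{LQ_k}+T_k$ on $I_k$. Moreover, $\E[\varepsilon_{u_{k-1}}\cdot z_u]=0$ on $I_k$. Therefore
\begin{align*}
 \tfrac12\|\varepsilon_{u_k}\|^2-\tfrac12\|\varepsilon_{u_{k-1}}\|^2&=\E\Big[-Q_k+\int_{I_k}(\varepsilon_u-\varepsilon_{u_{k-1}})\cdot z_u\,\frac{\mathrm du}{u}\Big]\\
 &\le\E\big[-Q_k+\sqrt{LQ_k}\,T_k+T_k^2\big]\le\Big(1+\frac L4\Big)\E T_k^2 .
\end{align*}
Finally, $T_k^2\le u_{k-1}^{-1}\int_{I_k}|z|^2\dd u$. Summing over $k$ proves (ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Suppose first that $\mu$ has compact support, and let $w^X,w^Y$ be as in Lemma \ref{lem:bridge}. Divide each block into $m$ equal intervals. Let $\chi_k^X,\chi_k^Y\in\R^{\nu m}$ collect the increments of $w^X,w^Y$ over the intervals of $I_k$, each divided by the square root of the length of the interval. Given $\G_{k-1}$, these two vectors form a coupling of the standard Gaussian measure on $\R^{\nu m}$. By Cauchy--Schwarz and Lemma \ref{lem:bridge}(iii),
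\begin{equation}\label{eq:chi}
 \sum_k\frac{\|\chi_k^Y-\chi_k^X\|^2}{u_k}\le72\,r^2 .
\end{equation}

Apply Theorem \ref{thm:gauss} conditionally on $\G_{k-1}$, as in (F3), with a new independent uniform variable $U_k$ for each $k$. We obtain curves $t\mapsto\chi_{k,t}$ from $\chi_k^X$ to $\chi_k^Y$. Each $\chi_{k,t}$ is standard Gaussian given $\G_{k-1}$, and
\[
 \|\chi_{k,t}-\chi_{k,t'}\|\le C_{\mathrm G}|t-t'|\,\|\chi^Y_k-\chi_k^X\|.
\]
The constant does not depend on $m$, because Theorem \ref{thm:gauss} is dimension-free.

Define $w^t$ as follows. Outside $[u_0,u_n]$ it has the increments $\mathrm dW$. On the grid of $I_k$ it has the normalised increments $\chi_{k,t}$. Between grid points we add new independent Brownian bridges, the same for all $t$.

Let $\Hc_k$ be generated by $\G_k$, by $U_1,\dots,U_k$ and by the new bridges in the first $k$ blocks. The increments of $w^t$ on $I_k$ are Brownian, $\Hc_k$-measurable and independent of $\Hc_{k-1}$. Its increments after $u_n$ are independent of $\Hc_n$. So $w^t$ is a Brownian motion, and $Z_t=Z(w^t)$ has law $\mu$ for every $t$.

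The difference $w^t-w^{t'}$ is piecewise linear. On $I_k$ its derivative $z$ has mean zero given $\Hc_{k-1}$, and $\int_{I_k}|z|^2\dd u=|\chi_{k,t}-\chi_{k,t'}|^2$. By Lemma \ref{lem:stable}(ii) and \eqref{eq:chi},
\[
 \|Z_t-Z_{t'}\|\le C_1r|t-t'|,\qquad C_1^2=72\Big(2+\frac L2\Big)e^LC_{\mathrm G}^2 .
\]

The Brownian motions $w^0$ and $w^X$ agree at all grid points and outside $[u_0,u_n]$. Hence $\sup|w^0-w^X|\to0$ in $L^2$ as $m\to\infty$, and the same holds for $w^1$ and $w^Y$. By Lemma \ref{lem:stable}(i), we can choose $m$ such that $\|Z_0-Z^X\|$ and $\|Z_1-Z^Y\|$ are at most $r/20$. By Proposition \ref{prop:routes}(ii), the endpoints $Z_0$ and $Z_1$ are then within $r/4$ of $X$ and $Y$. Lemma \ref{lem:iterate} now gives a flow of speed $C_0r$ from $X$ to $Y$, with the absolute constant $C_0=3C_1$.

Now let $\mu$ be any log-concave probability measure. It has a finite second moment. Let $\mu_j$ be $\mu$ conditioned on the ball of radius $j$ about the origin; this measure is log-concave. Put $X_j=X$ if $|X|\le j$, and let $X_j$ be an independent sample of $\mu_j$ otherwise. Define $Y_j$ in the same way. Then $(X_j,Y_j)$ is a coupling of $\mu_j$ which converges to $(X,Y)$ in $L^2$. By (F2), the corresponding flows converge in law along a subsequence to a flow of speed $C_0r$ for $\eta$. By (F1), the theorem follows. \qed

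\section{Back from generalised flows to diffeomorphisms}\label{sec:diffeo}

We recall Shnirelman's approximation theorem \cite{Sh2}; see also \cite[Section 1]{AF}.

\begin{thm}[Shnirelman]\label{thm:approx}
Let $M=[0,1]^\nu$ with $\nu\ge3$, and let $\psi\in\Dcal(M)$. Let $q$ be a generalised incompressible flow of finite action for the coupling $(\Id,\psi)_\sharp\mathcal L^\nu$. Then there are smooth paths $\varphi^j$ in $\Dcal(M)$ from $\Id$ to $\psi$ such that $\int_0^1\|\dot\varphi_t^j\|_{L^2}^2\dd t\to\mathcal A(q)$.
\end{thm}

\begin{proof}[Proof of Corollary \ref{coro:main}]
Both distances are right-invariant, so we may assume that $g=\Id$. Lebesgue measure on $M$ is log-concave. Theorem \ref{thm:main} gives a generalised flow $q$ for $(\Id,f)_\sharp\mathcal L^\nu$ with $\mathcal A(q)\le C_0^2\|f-\Id\|_{L^2}^2$. The length of a path is at most the square root of its action. Hence Theorem \ref{thm:approx} yields
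\[
 \dist_{\Dcal(M)}(f,\Id)\le\mathcal A(q)^{1/2}\le C_0\|f-\Id\|_{L^2}.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:lower}
Let $\mu$ be symmetric about the origin, and let $Y=-X$. Every incompressible flow stays on the sphere of radius $\|X\|$ in $L^2$, and here it joins two antipodal points. Its length is therefore at least $\pi\|X\|=\frac\pi2\|X-Y\|$; compare Brenier's examples in \cite{B}. So $C_0\ge\pi/2$ in Theorem \ref{thm:main}.

The reflection of the cube in its centre is an $L^2$-limit of elements of $\Dcal(M)$ \cite{BG}. The angle on this sphere is continuous in $L^2$. Thus, in every dimension $\nu\ge3$, the best constant in Corollary \ref{coro:main} lies between $\pi/2$ and $C_0$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AF} L.~Ambrosio and A.~Figalli. Geodesics in the space of measure-preserving maps and plans. \emph{Arch. Ration. Mech. Anal.}, 194:421--462, 2009.

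\bibitem{AK} V.~I. Arnold and B.~A. Khesin. \emph{Topological methods in hydrodynamics}. Springer, second edition, 2021.

\bibitem{BL} H.~J. Brascamp and E.~H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.}, 22:366--389, 1976.

\bibitem{B} Y.~Brenier. The least action principle and the related concept of generalized flows for incompressible perfect fluids. \emph{J. Amer. Math. Soc.}, 2:225--255, 1989.

\bibitem{BG} Y.~Brenier and W.~Gangbo. $L^p$ approximation of maps by diffeomorphisms. \emph{Calc. Var. Partial Differential Equations}, 16:147--164, 2003.

\bibitem{C} L.~A. Caffarelli. Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.}, 214:547--563, 2000.

\bibitem{ChP} L.-P. Chaintron and M.~Picco. A Dacorogna--Moser construction of transport maps on $\R^d$ with application to geodesics on the space of couplings. arXiv:2607.23241, 2026.

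\bibitem{CP} S.~Chewi and A.-A. Pooladian. An entropic generalization of Caffarelli's contraction theorem via covariance inequalities. \emph{C. R. Math. Acad. Sci. Paris}, 361:1471--1482, 2023.

\bibitem{DHM} T.~D. Drivas, P.~Heslin and G.~Misio{\l}ek. Distance geometry and a hydrodynamical Hopf--Rinow criterion. arXiv:2610.03926, 2026.

\bibitem{EM} A.~El Alaoui and A.~Montanari. An information-theoretic view of stochastic localization. \emph{IEEE Trans. Inform. Theory}, 68:7423--7426, 2022.

\bibitem{E} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.}, 23:532--569, 2013.

\bibitem{ELS} R.~Eldan, J.~Lehec and Y.~Shenfeld. Stability of the logarithmic Sobolev inequality via the F\"ollmer process. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 56:2253--2269, 2020.

\bibitem{EMZ} R.~Eldan, D.~Mikulincer and A.~Zhai. The CLT in high dimensions: quantitative bounds via martingale embedding. \emph{Ann. Probab.}, 48:2494--2524, 2020.

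\bibitem{GJ} N.~Gozlan and N.~Juillet. On a mixture of Brenier and Strassen theorems. \emph{Proc. Lond. Math. Soc.}, 120:434--463, 2020.

\bibitem{KL} B.~Klartag and J.~Lehec. Thin-shell bounds via parallel coupling. arXiv:2507.15495, 2025.

\bibitem{L} J.~Lehec. Representation formula for the entropy and functional inequalities. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 49:885--899, 2013.

\bibitem{MS} D.~Mikulincer and Y.~Shenfeld. The Brownian transport map. arXiv:2111.11521, 2021.

\bibitem{SZ1} S.~Schiffer and M.~Zizza. On incompressible flows in discrete networks and Shnirelman's inequality. arXiv:2410.01576, 2024.

\bibitem{SZ2} S.~Schiffer and M.~Zizza. On Shnirelman's inequality in 2D: Irreversible behavior and Euler--Lagrange variational formulation. arXiv:2609.31294, 2026.

\bibitem{Sh1} A.~I. Shnirelman. The geometry of the group of diffeomorphisms and the dynamics of an ideal incompressible fluid. \emph{Mat. Sb. (N.S.)}, 128(170):82--109, 1985.

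\bibitem{Sh2} A.~I. Shnirelman. Generalized fluid flows, their approximation and applications. \emph{Geom. Funct. Anal.}, 4:586--620, 1994.

\bibitem{Z} M.~Zizza. An alternative approach to the discrete Shnirelman's inequality. arXiv:2407.09377, 2024.

\end{thebibliography}
\end{document}
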